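\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{applemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Ag}{\mathcal{A}_{g}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fr}{\mathrm{fr}}
\DeclareMathOperator{\Sym}{Sym}
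\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lift}{Lift}

\begin{document}
\title{Moduli of degenerate abelian varieties near compactified Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Degenerate abelian varieties and the Torelli map}
We work over $\CC$ and fix $g\geq 2$. The stack $\Ag$ of principally polarized abelian varieties is smooth of dimension $g(g+1)/2$, and its tangent bundle is the symmetric square of the Lie algebra of the universal family. This picture extends to semiabelian degenerations. On a toroidal compactification the Kodaira--Spencer isomorphism acquires logarithmic poles \cite{FC}. Alexeev constructed a moduli stack of polarized varieties with an action of a semiabelian group \cite{Al1}, and a Torelli morphism to it from the stack of stable curves \cite{Al2}. A logarithmic version is due to Olsson \cite{Ol}.

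Now let $C$ be an integral projective curve with arbitrary planar singularities. Its compactified Jacobian still resembles an abelian variety. It is integral, its dualizing sheaf is trivial, it has an ample theta divisor, and the cohomology of its structure sheaf is an exterior algebra \cite{AIK,So,Ar}. However, once $C$ has a singularity other than a node, $\Pic^{0}(C)$ has a unipotent part, and the compactified Jacobian belongs to none of the moduli spaces above. The Torelli map to these spaces does not even extend to a cuspidal curve, since its limit depends on the elliptic tail produced by stable reduction.

This leaves the problem of extending the moduli theory of abelian varieties to such degenerations. Is there a smooth moduli stack, with $\Ag$ as a dense open substack, that contains all of these compactified Jacobians? We show that there is. It suffices to allow arbitrary commutative groups.

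\begin{definition}\label{def stack}
Let $\fA_{g}$ be the stack whose objects over $S$ are the following triples $(G,X,L)$.
\begin{enumerate}
\item $X$ is a proper flat algebraic space over $S$ with geometrically integral fibers of dimension $g$.
\item $G$ is a smooth commutative group space over $S$ with connected fibers. It acts on $X$, and every geometric fiber has a dense orbit with trivial stabilizer.
\item $L\in\Pic_{X/S}(S)$ is ample with Euler characteristic $1$ on every fiber.
\end{enumerate}
\end{definition}

This is an algebraic stack (Corollary~\ref{algebraic}). The triples in which $G$ is an abelian scheme form an open substack, which is $\Ag$ by \cite[Theorem 1.2.3]{Al1}. Let $\fM_{g}$ be the stack of integral projective curves of arithmetic genus $g$ with planar singularities. Sending a curve to its generalized Jacobian, its compactified Jacobian of degree $g-1$ and the theta bundle defines the Torelli morphism
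$$\mathfrak{t}:\fM_{g}\rightarrow\fA_{g}.$$

Smoothness of such a stack is not formal. Alexeev's stack has components other than the closure of $\Ag$ \cite{Al3}, and $\fA_{1}$ is reducible at the cuspidal cubic (Remark~\ref{genus one}). We have not seen the problem formulated as a conjecture, and we know of no earlier result on it for non-nodal curves.

\subsection{Summary of the article}
Our main result is the following.

\begin{theorem}\label{main smooth}
For every $C\in\fM_{g}$, the stack $\fA_{g}$ is smooth of dimension $g(g+1)/2$ at $\mathfrak{t}(C)$.
\end{theorem}

We also determine the boundary. Recall that a divisor is free if its sheaf of logarithmic vector fields is locally free \cite{Sa}.

\begin{theorem}\label{main boundary}
There is a smooth irreducible open substack $\fU\subseteq\fA_{g}$, containing $\Ag$ and the image of $\mathfrak{t}$, with the following properties.
\begin{enumerate}
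\item The total space of the universal family over $\fU$ is smooth.
\item $D=\fU\setminus\Ag$ is a free divisor, and the Kodaira--Spencer isomorphism of $\Ag$ extends to an isomorphism $T_{\fU}(-\log D)\simeq\Sym^{2}\Lie G$.
\item Up to smooth maps of analytic germs, $(\fU,D)$ at $\mathfrak{t}(C)$ is the base of the versal deformation of the singularities of $C$, together with its discriminant.
\end{enumerate}
\end{theorem}

In particular, the compactified Jacobian of every $C\in\fM_{g}$ is a fiber of a family with smooth total space whose base dominates $\Ag$. Finally, the local Torelli theorem keeps its classical form.

\begin{theorem}\label{main torelli}
The morphism $\mathfrak{t}$ is unramified at $C$ if and only if $g=2$ or $C$ is not hyperelliptic. In that case its conormal space is the kernel of $\Sym^{2}H^{0}(\omega_{C})\rightarrow H^{0}(\omega_{C}^{2})$.
\end{theorem}

The stack $\fU$ is not separated, so it is not a compactification of $\Ag$. We make no claim about reducible curves, or about points of $\fA_{g}$ outside $\fU$.

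Here is the idea of the proof. Since $\mathfrak{t}(C)$ lies in the closure of $\Ag$, it is enough to compute a tangent space. Let $M\rightarrow B$ be the compactified Jacobian of a versal family of curves. We express $\Omega_{M/B}$ through $O_{M}$ and $O_{W}$, where $W$ parameterizes a sheaf together with a point at which it is not locally free. The variety $W$ behaves like a family of abelian varieties of dimension $g-1$, and we compute its cohomology. The tangent space is then controlled by two facts about the Tjurina scheme of $C$: the de Rham cohomology of $C$ surjects onto its coordinate ring, and the canonical system embeds it.

We use Arinkin's computation of the cohomology of the Poincar\'e line bundle \cite{Ar}. Like \cite{Ar}, and like \cite{Li} for Hitchin fibers of reductive groups, we identify sheaves on a large open part of the versal family and extend by Cohen--Macaulayness. As in \cite{Li}, the explicit calculations take place on fibers with nodal singularities. The role of Fitting ideals in the deformation theory of $M\rightarrow B$ is due to Fantechi, G\"ottsche and van Straten \cite{FGS}. Our computation of $H^{\bullet}(O_{W})$ from a polarization and Koll\'ar's theorem is close to arguments of Matsushita \cite{Ma} and Arinkin--Fedorov \cite{AF} for integrable systems.

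\subsection{Organization of the paper}
Section 2 recalls the facts that we need about curves and compactified Jacobians.

Section 3 replaces the group action by commuting vector fields and describes the first order deformations cohomologically.

Section 4 studies $W$. Its main result is Theorem~\ref{tangent}, which computes the space of first order deformations.

Section 5 proves the three theorems above.

Appendix A contains a calculation for a curve with one node, and Appendix B a lemma on finite algebras. Both are used in Subsection 4.2.

\subsection{Notations}
Base schemes are locally of finite type over $\CC$. On an affine scheme we identify coherent sheaves with modules. If $N$ is a module or a scheme over $B$ and $b\in B$ is a closed point, then $N_{b}$ is its fiber. Duals of locally free modules are denoted by $N^{*}$.

\section{Review about compactified Jacobians}
This section fixes the family that is used in the rest of the paper. The main references are \cite{AIK}, \cite{Ar}, \cite{FGS} and \cite{MRV}.

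\subsection{Versal families of curves}
The stack $\fM_{g}$ is smooth. Let $B\rightarrow\fM_{g}$ be a smooth morphism, with $B=\operatorname{Spec}R$ connected. Let $p:\cC\rightarrow B$ be the family of curves, $\omega$ its dualizing sheaf, and $C=\cC_{b}$ a fixed closed fiber. To shrink $B$ means to replace it by a connected affine \'etale neighborhood of $b$. After shrinking, $p$ has a section through its smooth locus, and
$$\fg=H^{1}(\cC,O_{\cC})$$
is a free $R$-module. We fix a basis $v_{1},\dots,v_{g}$ of it. By duality $\fg^{*}=H^{0}(\cC,\omega)$.

Locally $\cC$ is a hypersurface $f=0$ in a smooth $B$-scheme with relative coordinates $x,y$. The equations $f=f_{x}=f_{y}=0$ define a closed subscheme $\Sigma=\operatorname{Spec}A$ of $\cC$, finite over $B$. The image of $\Omega_{\cC/B}\rightarrow\omega$ is $I_{\Sigma}\,\omega$, and $\cN=\mathcal{E}xt^{1}(\Omega_{\cC/B},O_{\cC})$ is a line bundle on $\Sigma$. We put $\tau=\dim A_{b}$, the total Tjurina number of $C$. Let $\Delta\subset B$ be the locus of singular curves. Let $B^{\circ}$ be the open locus of curves that are smooth or have a single node as their only singularity, and let $\Sigma^{\circ}$ be its preimage in $\Sigma$.

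The following are standard consequences of versality; see for instance \cite[Section 4]{MRV}.

\begin{proposition}\label{versal}
\begin{enumerate}
\item The Kodaira--Spencer map $T_{B}\rightarrow\cN$ is a surjection of $R$-modules.
\item $\cC$ and $\Sigma$ are smooth, and $\Sigma$ has pure dimension $\dim B-1$. Hence $A$ has projective dimension at most one over $R$.
\item $B\setminus B^{\circ}$ has codimension at least two. Hence $\Sigma^{\circ}$ is dense in $\Sigma$.
\end{enumerate}
\end{proposition}

The curve $C$ is called hyperelliptic if it has a morphism of degree two to $\mathbb{P}^{1}$. In that case $\omega_{C}$ is the pullback of $O(g-1)$, and so are all its sections. Otherwise $\omega_{C}$ is very ample and $\Sym^{2}H^{0}(\omega_{C})\rightarrow H^{0}(\omega_{C}^{2})$ is surjective. For these facts about integral Gorenstein curves see \cite{KM}.

After shrinking $B$ we may choose $\eta_{0}\in\fg^{*}$ that vanishes nowhere on $\Sigma$. We use it to trivialize $\omega|_{\Sigma}$. Restriction of sections then gives an $R$-linear map
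$$\ev:\fg^{*}\rightarrow A,\qquad \ev(\eta_{0})=1 .$$
We regard it as a nowhere vanishing element $\lambda\in\fg\otimes A$, and put $\fa=(\fg\otimes A)/A\lambda$.

\begin{lemma}\label{generates}
The image of $\ev:\fg_{b}^{*}\rightarrow A_{b}$ generates $A_{b}$ as an algebra.
\end{lemma}
\begin{proof}
We have to show that the canonical map is a closed embedding on $\Sigma_{b}$. This is clear if $C$ is not hyperelliptic. If it is, then locally over $\mathbb{P}^{1}$ it has an equation $y^{2}=h(x)$, and $y$ vanishes on $\Sigma_{b}$. So $\Sigma_{b}$ embeds in $\mathbb{P}^{1}$, and $O(g-1)$ is very ample because $g\geq2$.
\end{proof}

\subsection{The compactified Jacobian}
Let $\pi:M\rightarrow B$ be the moduli space of rank one torsion free sheaves of Euler characteristic zero on the fibers of $p$. Let $\cF$ be a universal sheaf on $\cC\times_{B}M$, and let $L$ be the inverse of its determinant of cohomology. We write $X=M_{b}$. The group $J=\Pic^{0}_{\cC/B}$ has Lie algebra $\fg$ and acts on $M$, so the $v_{i}$ are commuting vertical vector fields on $M$. The line bundles form an open $J$-torsor $M^{\mathrm{lb}}\subseteq M$.

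Contraction with $c_{1}(L)\in H^{1}(M,\Omega_{M/B})$ defines
$$\theta:\fg\rightarrow H^{1}(M,O_{M}).$$
Up to sign this is the derivative of $a\mapsto t_{a}^{*}L\otimes L^{-1}$, where $t_{a}$ is the action of $a\in J$. That family of line bundles is the inverse of the Poincar\'e line bundle.

\begin{proposition}\label{jacobian}
\begin{enumerate}
\item $\pi$ is flat and projective. Its fibers are integral local complete intersections of dimension $g$, and $M^{\mathrm{lb}}$ is dense in each of them \cite{AIK}. The bundle $L$ is relatively ample \cite{So}.
\item $M$ is smooth. For $F\in M_{b}$ and $c\in C$, every first order deformation of the pair $(\widehat{O}_{C,c},\widehat{F}_{c})$ is induced by a tangent vector to $M$ at $F$ \cite[Sections A and B]{FGS}.
\item $\omega_{M/B}$ is trivial, and $\theta$ induces an isomorphism $\bigwedge^{\bullet}\fg\simeq H^{\bullet}(M,O_{M})$, compatible with base change \cite{Ar}.
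\end{enumerate}
\end{proposition}

Let $\alpha:\cC\rightarrow M$ be the Abel map. It sends $c$ to its ideal sheaf $I_{c}$, twisted by a multiple of the chosen section of $p$. We have $\alpha^{*}\circ\theta=\pm\mathrm{id}_{\fg}$, since this holds over the dense locus of smooth curves.

We also need the classical description of the nodal fibers; see \cite{OS} and \cite{CMKV}.

\begin{proposition}\label{nodal}
Suppose that the only singularity of $C$ is one node. Let $\nu:\widetilde{C}\rightarrow C$ be the normalization.
\begin{enumerate}
\item $Y=X\setminus M^{\mathrm{lb}}$ consists of the sheaves $\nu_{*}N$ with $N$ invertible. It is a torsor under $\Pic^{0}(\widetilde{C})$, and $L|_{Y}$ is a principal polarization.
\item The normalization $\widetilde{X}$ of $X$ is a $\mathbb{P}^{1}$-bundle over an abelian torsor. The variety $X$ is obtained from it by gluing two disjoint sections, each of which maps isomorphically onto $Y$.
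\item Write $\cC$ near the node as $xy=t$, where $t$ is a reduced equation of $\Delta$. Near a point of $Y$, the space $M$ is analytically the hypersurface $z_{1}z_{2}=t$ in $B\times\CC^{g+1}$. Near the node, $\cF$ is the cokernel of
$\left(\begin{smallmatrix}x&z_{1}\\ z_{2}&y\end{smallmatrix}\right)$.
\end{enumerate}
\end{proposition}

In this situation the kernel of $\ev$ is $H^{0}(\omega_{\widetilde{C}})$. Hence the stabilizer in $\fg_{b}$ of every point of $Y$ is $\CC\lambda$, and the fiber of $\fa$ at the node is the Lie algebra of $\Pic^{0}(\widetilde{C})$.

\section{Frames and first order deformations}
In this section we describe $\fA_{g}$ by means of vector fields. We then express its first order deformations through Lie algebra cohomology.

\subsection{Frames}
Let $\fA_{g}^{\fr}\rightarrow\fA_{g}$ be the $\mathrm{GL}_{g}$-torsor of bases of $\Lie G$. Let $X\rightarrow S$ be as in Definition~\ref{def stack}. By a \emph{frame} on $X$ we mean a tuple $v=(v_{1},\dots,v_{g})$ of commuting $O_{S}$-linear derivations of $O_{X}$ that are linearly independent at the generic point of every fiber.

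\begin{lemma}\label{frames}
$\fA_{g}^{\fr}$ is equivalent to the stack of triples $(X,v,L)$ in which $v$ is a frame. Over $S=\operatorname{Spec}\CC$, the vector fields that commute with a frame are its linear combinations.
\end{lemma}
\begin{proof}
A basis of $\Lie G$ gives a frame. We have to recover $G$ from a frame, and we may do this locally on $S$, where $X$ is projective. Let $Z\subseteq\Aut(X/S)$ be the closed subgroup scheme that fixes all $v_{i}$. Let $X^{\circ}\subseteq X$ be the open set where $X\rightarrow S$ is smooth and the $v_{i}$ are a basis of the relative tangent bundle.

Suppose first that $S=\operatorname{Spec}\Lambda$, with $\Lambda$ local Artinian. Let $\zeta$ be a $\Lambda$-derivation of $O_{X}$ that commutes with the frame. On $X^{\circ}$ write $\zeta=\sum a_{i}v_{i}$. Then $v_{j}a_{i}=0$ for all $i,j$, so $a_{i}\in\Lambda$. Since $X^{\circ}$ is schematically dense, the equality holds on $X$. This proves the second claim. Taking logarithms, it also shows that the elements of $Z(\Lambda)$ that reduce to the identity are exactly the $\exp(\sum a_{i}v_{i})$, with the $a_{i}$ in the maximal ideal.

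For general $S$ it follows that $Z$ is smooth along its unit section, with formal group $\widehat{\mathbb{G}}_{a}^{g}$. By \cite[VI$_{\mathrm B}$, 3.10]{SGA3}, the identity components of the fibers form a smooth open subgroup scheme $Z^{0}$. It is commutative because its formal group is. On each fiber it acts faithfully with a dense orbit, so the stabilizer of that orbit is trivial. Finally, if the frame comes from a group $G$, then $G\rightarrow Z^{0}$ is \'etale and bijective on geometric fibers, hence an isomorphism.
\end{proof}

\begin{corollary}\label{algebraic}
$\fA_{g}$ is an algebraic stack, locally of finite type, and $\Ag$ is open in it.
\end{corollary}
\begin{proof}
The stack of pairs $(X,L)$ is algebraic and locally of finite type, by the theory of Hilbert schemes. Derivations of $O_{X}$ are parameterized by an affine scheme of finite type over the base \cite[7.7.8]{EGA}. Commutativity is a closed condition and generic independence is an open one. So $\fA_{g}^{\fr}$ is algebraic, and so is its quotient by $\mathrm{GL}_{g}$. The substack $\Ag$ is given by the open condition $X^{\circ}=X$.
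\end{proof}

\begin{rem}\label{genus one}
Let $X$ be the cuspidal cubic, and let $z$ be the coordinate on its smooth locus $\mathbb{A}^{1}$. The frames $(1+cz)\partial_{z}$, $c\in\CC$, deform the action of $\mathbb{G}_{a}$ to an action of $\mathbb{G}_{m}$. For $c\neq0$ the frame vanishes at a smooth point. This zero persists in every deformation, so the triple is not a limit of elliptic curves. Thus Theorem~\ref{main smooth} fails for $g=1$. The hypothesis $g\geq2$ enters its proof through Lemma~\ref{generates}.
\end{rem}

\subsection{Equivariant cohomology}
We return to the family $M\rightarrow B$. An \emph{equivariant sheaf} on $M$ is a coherent sheaf $\cE$ with commuting operators $\partial_{1},\dots,\partial_{g}$ such that $\partial_{i}(fs)=v_{i}(f)s+f\partial_{i}s$. Examples are $O_{M}$, and $\Omega_{M}$ and $\Omega_{M/B}$ with the Lie derivatives. We write $H^{i}_{\fg}(\cE)$ for the hypercohomology of the Koszul complex $\cE\otimes\bigwedge^{\bullet}\fg^{*}$ of these operators. It is an $R$-module, and there is a spectral sequence
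\begin{equation}\label{ss}
E_{1}^{i,j}=\textstyle\bigwedge^{i}\fg^{*}\otimes H^{j}(\cE)\ \Longrightarrow\ H^{i+j}_{\fg}(\cE).
\end{equation}
In particular $H^{i}_{\fg}(\cE)=0$ for $i>2g$. We use the same notation on any scheme with $g$ commuting derivations.

\begin{lemma}\label{H}
The module $H=H^{1}_{\fg}(O_{M})$ fits into an exact sequence
$$0\rightarrow\fg^{*}\rightarrow H\rightarrow H^{1}(O_{M})\rightarrow0 .$$
Moreover $H^{\bullet}_{\fg}(O_{M})=\bigwedge^{\bullet}H$, compatibly with base change.
\end{lemma}
\begin{proof}
By Proposition~\ref{jacobian}, the page $E_{1}$ of \eqref{ss} is the exterior algebra on the free module $\fg^{*}\oplus H^{1}(O_{M})$. Over $B\setminus\Delta$ it is the Hodge--de Rham spectral sequence of a family of abelian varieties. So all the differentials vanish generically, and hence everywhere. The spectral sequence is multiplicative, which gives the ring structure. Base change holds because all the cohomology modules are free.
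\end{proof}

Let $T^{1}(X,v)$ be the space of first order deformations of the fiber $X$ together with its frame. Contraction with the frame is a map of equivariant sheaves
$$\iota:\Omega_{X}\rightarrow\fg_{b}^{*}\otimes O_{X}.$$

\begin{lemma}\label{duality}
\begin{enumerate}
\item $T^{1}(X,v)$ is dual to $H^{2g-1}_{\fg}(\Omega_{X})$.
\item The dual of $H^{2g-1}_{\fg}(\iota)$ is a map $j:H_{b}\otimes\fg_{b}\rightarrow T^{1}(X,v)$. The deformation of $X$ underlying $j(h\otimes w)$ is locally trivial. Up to sign its class in $H^{1}(T_{X})$ is $\bar{h}\cdot w$, where $\bar{h}$ is the image of $h$ in $H^{1}(O_{X})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $X$ is reduced, a first order deformation $X'$ of $X$ is the same as an extension $0\rightarrow O_{X}\rightarrow\cE\rightarrow\Omega_{X}\rightarrow0$. Explicitly, $\cE=\Omega_{X'/\CC}|_{X}$ and $O_{X'}=O_{X}\times_{\Omega_{X}}\cE$. These formulas identify lifts of the frame to $X'$ with equivariant structures on the extension. Hence
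$$T^{1}(X,v)=\Ext^{1}_{\mathcal{U}}(\Omega_{X},O_{X}),$$
where $\mathcal{U}$ is the sheaf of rings generated by $O_{X}$ and commuting symbols $\partial_{i}$ with $[\partial_{i},f]=v_{i}(f)$.

Let $\cE$ be a locally free equivariant sheaf. Its Koszul resolution by the locally free $\mathcal{U}$-modules $\mathcal{U}\otimes\bigwedge^{k}\fg_{b}\otimes\cE$ gives $\Ext^{i}_{\mathcal{U}}(\cE,O_{X})=H^{i}_{\fg}(\cE^{*})$. Consider the product
$$H^{i}_{\fg}(\cE^{*})\otimes H^{2g-i}_{\fg}(\cE)\rightarrow H^{2g}_{\fg}(O_{X})=\det\fg_{b}^{*}\otimes H^{g}(O_{X}).$$
Since $\omega_{X}\simeq O_{X}$, Serre duality shows that it is perfect on the pages $E_{1}$ of \eqref{ss}. So it is perfect. The same statements follow for bounded complexes of locally free equivariant sheaves. We apply them to the equivariant resolution
\begin{equation}\label{conormal}
0\rightarrow\Omega_{B,b}\otimes O_{X}\rightarrow\Omega_{M}|_{X}\rightarrow\Omega_{X}\rightarrow0,
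\end{equation}
which is exact on the left because $X$ is reduced. This proves (1).

By naturality, $j$ is the pullback of extensions along $\iota$, defined on $\Ext^{1}_{\mathcal{U}}(\fg_{b}^{*}\otimes O_{X},O_{X})=H_{b}\otimes\fg_{b}$. Forgetting the equivariant structures gives (2).
\end{proof}

\section{The critical locus}
In Subsection 4.1 we compare $\Omega_{M/B}$ with the trivial bundle $\fg^{*}\otimes O_{M}$. In Subsection 4.2 we compute the cohomology of the quotient and deduce the dimension of $T^{1}(X,v)$.

\subsection{The structure of the critical locus}
Let $W\subset\cC\times_{B}M$ be the subscheme defined by the first Fitting ideal of $\cF$. Its points are the pairs $(c,F)$ such that $F$ is not free at $c$. It is stable under the action of $J$ on the second factor. Let $q:W\rightarrow M$ be the projection.

\begin{lemma}\label{W}
\begin{enumerate}
\item $W$ is normal and Cohen--Macaulay of pure dimension $\dim M-2$, and it has rational singularities.
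\item $W\subseteq\Sigma\times_{B}M$. In particular $q$ is finite.
\item The projection $\rho:W\rightarrow\Sigma$ is flat and projective of relative dimension $g-1$. It has the section $\sigma(c)=(c,\alpha(c))$, and it is smooth along this section.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(c,F)$ be a closed point of $W$. Near $c$ write $\cC=\{f=0\}$ in a smooth $B$-scheme $S$ with relative coordinates $x,y$. The sheaf $\cF$ is flat over $M$, and its fibers are Cohen--Macaulay of dimension one. So near $(c,F)$ in the smooth scheme $S\times_{B}M$, it is the cokernel of a square matrix $\varphi$ of size $m\geq2$ with $\varphi(c,F)=0$. Since $\cF$ has rank one on the integral divisor $\cC\times_{B}M$, we may assume that $\det\varphi=f$. The scheme $W$ is defined by the minors of $\varphi$ of size $m-1$.

We claim that $\varphi$, viewed as a map to the space of matrices, is smooth at $(c,F)$. Let $\varphi_{0}$ be its restriction to the fiber over $F$, and let $E$ be a constant matrix. The cokernel of $\varphi_{0}+\epsilon E$, on the curve $\det(\varphi_{0}+\epsilon E)=0$, is a first order deformation of the local pair. By Proposition~\ref{jacobian}(2) it is induced by a tangent vector $\xi$ to $M$. Let $\varphi_{0}+\epsilon\varphi_{\xi}$ be the restriction of $\varphi$ along $\xi$. An isomorphism between the two deformations lifts to an automorphism $1+\epsilon\zeta$ of $\CC[[x,y]][\epsilon]$, with $\zeta$ a vector field, and then to the two resolutions. Therefore
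$$E=\varphi_{\xi}+\zeta(\varphi_{0})+P\varphi_{0}+\varphi_{0}Q$$
for some matrices $P,Q$. Evaluating at $c$ shows that $E$ is in the image of $d\varphi$. This proves the claim.

The variety of square matrices of corank at least two has codimension four. It is normal and Cohen--Macaulay with rational singularities \cite[Section 6.1]{We}. This gives (1). Part (2) follows from $f_{x}=\tr(\operatorname{adj}(\varphi)\varphi_{x})$ and the same formula for $f_{y}$.

A fiber of $\rho$ embeds in a fiber of $M\setminus M^{\mathrm{lb}}\rightarrow B$, so its dimension is at most $g-1=\dim W-\dim\Sigma$. Since $W$ is Cohen--Macaulay and $\Sigma$ is smooth, $\rho$ is flat. For $c\in\Sigma$ the ideal $I_{c}$ needs exactly two generators at $c$. As $\Sigma$ is reduced, $\sigma$ is a section of $\rho$. Along this section $m=2$, so $W$ is smooth there. A morphism of smooth varieties is smooth along any section, which proves (3).
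\end{proof}

\begin{proposition}\label{sequences}
The sheaf $\omega_{W/\Sigma}$ is the pullback of a line bundle on $\Sigma$, and there are exact sequences
\begin{gather}
0\rightarrow\fg\otimes O_{M}\rightarrow T_{M}\rightarrow\pi^{*}T_{B}\rightarrow q_{*}\rho^{*}\cN\rightarrow0,\label{tangent seq}\\
0\rightarrow\Omega_{M/B}\rightarrow\fg^{*}\otimes O_{M}\rightarrow q_{*}O_{W}\rightarrow0 .\label{cotangent seq}
\end{gather}
The last map in \eqref{tangent seq} is induced by the Kodaira--Spencer map of $\cC$. The last map in \eqref{cotangent seq} is $\eta\otimes f\mapsto\ev(\eta)\,f|_{W}$, so \eqref{cotangent seq} is equivariant.
\end{proposition}
\begin{proof}
The set $M\setminus M^{\mathrm{lb}}$ has codimension at least two in $M$, and its points of codimension two lie over $B^{\circ}$. The kernel of $T_{M}\rightarrow\pi^{*}T_{B}$ is reflexive and equals $\fg\otimes O_{M}$ on $M^{\mathrm{lb}}$, hence everywhere. So the cokernel $\mathcal{T}$ has projective dimension at most two. Its associated points have codimension at most two, and therefore lie over $B^{\circ}$.

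The map $\pi^{*}T_{B}\rightarrow q_{*}\rho^{*}\cN$ is surjective, by Proposition~\ref{versal}(1) and Lemma~\ref{W}(2). Over $B^{\circ}$ it identifies $\mathcal{T}$ with $q_{*}\rho^{*}\cN$. Indeed, in the coordinates of Proposition~\ref{nodal}(3) both are the module $O_{M}/(z_{1},z_{2})$ generated by $\partial_{t}$. The associated points of $q_{*}\rho^{*}\cN$ also lie over $B^{\circ}$, because $W$ is reduced and flat over $\Sigma$. So the map factors through $\mathcal{T}$, and the kernel of $\mathcal{T}\rightarrow q_{*}\rho^{*}\cN$ has no associated points. This proves \eqref{tangent seq}.

Dualizing, and using duality for the finite morphism $q$, we obtain
$$0\rightarrow\Omega_{M/B}\rightarrow\fg^{*}\otimes O_{M}\rightarrow q_{*}\mathcal{K}\rightarrow0,\qquad\mathcal{K}=\omega_{W}\otimes q^{*}\omega_{M}^{-1}\otimes\rho^{*}\cN^{-1}.$$
The sheaf $\mathcal{K}$ is torsion free of rank one on $W$. Since $q$ is affine, the adjoint map $\fg^{*}\otimes O_{W}\rightarrow\mathcal{K}$ is surjective. It kills the image of $q^{*}\Omega_{M/B}$. Over $B^{\circ}$ the stabilizers along $W$ are spanned by $\lambda$, so there this image is the kernel of $\ev:\fg^{*}\otimes O_{W}\rightarrow O_{W}$. Hence the adjoint map kills that kernel everywhere, and it factors through a surjection $O_{W}\rightarrow\mathcal{K}$. Such a surjection is an isomorphism. This gives \eqref{cotangent seq}. It also gives the claim about $\omega_{W/\Sigma}$, because $\omega_{M/B}$ is trivial.
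\end{proof}

\begin{corollary}\label{free along section}
The action of $J$ induces an isomorphism $\fa\simeq\sigma^{*}T_{W/\Sigma}$.
\end{corollary}
\begin{proof}
The vector field $\lambda$ vanishes on $W$, since it does so over $\Sigma^{\circ}$. So the map is defined. For $c\in\Sigma$, the first Fitting ideal of $I_{c}$ is $I_{c}$. Hence the fiber of $q_{*}O_{W}$ at $\alpha(c)$ has dimension one. By \eqref{cotangent seq}, so does the stabilizer of $\alpha(c)$ in the Lie algebra. The map is therefore injective on fibers, and both sides have rank $g-1$.
\end{proof}

\subsection{Cohomology of the critical locus}
The goal of this subsection is the following.

\begin{theorem}\label{tangent}
The space $T^{1}(X,v)$ has dimension $2g^{2}$. It is spanned by the image of $j$ and the image of the Kodaira--Spencer map $T_{B,b}\rightarrow T^{1}(X,v)$.
\end{theorem}

If $C$ is smooth, we may take $\Sigma$ to be empty in what follows. Since $\Sigma$ is finite over $B$, any vector bundle of constant rank on $\Sigma$ becomes trivial after shrinking $B$. We do this when needed.

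\begin{proposition}\label{cohomology of W}
The restriction map $\bigwedge^{\bullet}\fg\otimes A\simeq H^{\bullet}(O_{M})\otimes A\rightarrow H^{\bullet}(O_{W})$ induces an isomorphism $\bigwedge^{\bullet}\fa\simeq H^{\bullet}(O_{W})$.
\end{proposition}
\begin{proof}
By Koll\'ar's theorem \cite[Theorem 2.1]{Ko}, the higher direct images of the canonical sheaf under a surjective projective morphism from a smooth variety are torsion free. We apply it to a resolution of each component of $W$. Since $W$ has rational singularities and $\omega_{W}$ is pulled back from $\Sigma$, the $A$-modules $H^{i}(O_{W})$ are torsion free.

Over $\Sigma^{\circ}$ the fibers $Y$ of $\rho$ are abelian torsors with Lie algebra $\fa$. The restriction of $\theta(w)$ to $Y$ is the contraction of $w$ with $c_{1}(L|_{Y})$, and $L|_{Y}$ is ample. So the proposition holds over $\Sigma^{\circ}$. By torsion freeness, restriction factors through maps
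$$\beta_{i}:\textstyle\bigwedge^{i}\fa\rightarrow H^{i}(O_{W})$$
that are generically isomorphisms. It suffices to show that $\beta_{i}$ is split injective, for then its complement is both torsion and torsion free.

Put $n=g-1$. Choose a basis $w_{1},\dots,w_{n}$ of $\fa$ and a generator $s$ of $\omega_{W/\Sigma}$. The trace map and $s$ define $\tr_{s}:H^{n}(O_{W})\rightarrow A$. On a fiber $Y$ as above we have $c_{1}(L|_{Y})=\sum\theta(w_{i})\otimes w_{i}^{*}$, and $c_{1}(L|_{Y})^{n}$ has degree $n!$. Expanding this power gives
$$\tr_{s}\beta_{n}(w_{1}\wedge\dots\wedge w_{n})=\pm\,\sigma^{*}\big(s(w_{1},\dots,w_{n})\big)$$
on $\Sigma^{\circ}$, and hence on $\Sigma$. The right hand side is a unit by Corollary~\ref{free along section}. Thus $(a,a')\mapsto\tr_{s}(\beta_{i}(a)\beta_{n-i}(a'))$ is a perfect pairing, and it provides a retraction of $\beta_{i}$.
\end{proof}

The $v_{i}$ act on $W$ by $A$-linear derivations. By the proposition, the page $E_{1}$ of \eqref{ss} for $O_{W}$ is generated over $A$ by the image of the page for $O_{M}$. So it degenerates as well, and we get:

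\begin{corollary}\label{e}
There is a nowhere vanishing element $e\in H\otimes A$ such that restriction induces an isomorphism
$$\textstyle\bigwedge^{\bullet}_{A}\big((H\otimes A)/Ae\big)\simeq H^{\bullet}_{\fg}(O_{W}).$$
\end{corollary}

We regard $e$ as an $R$-linear map $\varepsilon:H^{*}\rightarrow A$. The next lemma says that this map is surjective, which is stronger than the nonvanishing of $e$.

\begin{lemma}\label{surjective}
The map $\varepsilon:H^{*}\rightarrow A$ is surjective.
\end{lemma}
\begin{proof}
Let $H_{\mathrm{dR}}$ be the first hypercohomology of the complex $O_{\cC}\xrightarrow{d}\omega$. As in Lemma~\ref{H}, its spectral sequence degenerates and its cohomology commutes with base change. So $H_{\mathrm{dR}}$ is an extension of $\fg$ by $\fg^{*}$. By Serre duality the cup product $\langle\,,\rangle$ on it, with values in $H^{1}(\omega)=R$, is perfect.

On a smooth fiber, the Abel map pulls the invariant form $\eta\in\fg^{*}$ back to $\pm\eta$. Hence $\alpha$ defines a map of complexes from $O_{M}\otimes\bigwedge^{\bullet}\fg^{*}$ to $O_{\cC}\rightarrow\omega$. The induced map $\alpha^{*}:H\rightarrow H_{\mathrm{dR}}$ is bijective on the submodules $\fg^{*}$ and on the quotients. We use it to identify $H$ with $H_{\mathrm{dR}}$.

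Since $d$ takes values in $I_{\Sigma}\,\omega$, restriction of $\omega$ to $\Sigma$ defines an $R$-linear map
$$\res:H\rightarrow A$$
that extends $\ev$. Both $\res$ and $\langle\,\cdot\,,e\rangle$ give $A$-linear surjections $H\otimes A\rightarrow A$. By Lemma~\ref{nodal kernel} in Appendix A they have the same kernel at every point of $\Sigma^{\circ}$. So they differ by a unit of $A$, and it is enough to prove that $\res:H\rightarrow A$ is surjective.

By Nakayama's lemma we may check this on a closed fiber $C$. Let $I\subset O_{C}$ be the ideal of $\Sigma_{b}$. We have an exact sequence
$$H_{b}\xrightarrow{\res}A_{b}\rightarrow\mathbb{H}^{2}(O_{C}\rightarrow I\omega_{C})\rightarrow\mathbb{H}^{2}(O_{C}\rightarrow\omega_{C})\rightarrow0,$$
whose last term has dimension one. By GAGA we may compute in the analytic topology. There the kernel of $O_{C}\rightarrow I\omega_{C}$ is the constant sheaf, and the cokernel has finite support. So $\mathbb{H}^{2}(O_{C}\rightarrow I\omega_{C})$ is a quotient of $H^{2}(C,\CC)$, which has dimension one because $C$ is irreducible. Hence $\res$ is surjective.
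\end{proof}

\begin{proof}[Proof of Theorem~\ref{tangent}]
Put $\overline{H}=(H\otimes A)/Ae$. The last map of \eqref{cotangent seq} induces on $H^{i}_{\fg}$ the map
$$r_{i}:\fg^{*}\otimes\textstyle\bigwedge^{i}H\rightarrow\bigwedge^{i}\overline{H},\qquad\eta\otimes h\mapsto\ev(\eta)\,h .$$
We claim that $r_{2g-1}$ and $r_{2g-2}$ are surjective.

Multiplication by $e$ identifies $\bigwedge^{i}\overline{H}$ with the kernel of multiplication by $e$ on $\bigwedge^{i+1}H\otimes A$. This kernel is a direct summand. Trivialize $\det H$, so that $\bigwedge^{k}H=\bigwedge^{2g-k}H^{*}$ and multiplication by $e$ becomes contraction. Up to sign the two maps are then
\begin{align*}
\fg^{*}\otimes H^{*}&\rightarrow A,&\eta\otimes u&\mapsto\ev(\eta)\varepsilon(u),\\
\fg^{*}\otimes\textstyle\bigwedge^{2}H^{*}&\rightarrow\ker(H^{*}\otimes A\rightarrow A),&\eta\otimes(u\wedge u')&\mapsto\ev(\eta)\big(u'\otimes\varepsilon(u)-u\otimes\varepsilon(u')\big).
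\end{align*}
The first is surjective by Lemma~\ref{surjective}. The second is surjective on every closed fiber, by Lemma~\ref{koszul} in Appendix B together with Lemmas~\ref{generates} and \ref{surjective}. This proves the claim.

The long exact sequence of \eqref{cotangent seq} now shows that $H^{2g}_{\fg}(\Omega_{M/B})=\fg^{*}\otimes\det H$ is free, and it gives an exact sequence
\begin{equation}\label{presentation}
0\rightarrow H^{2g-1}_{\fg}(\Omega_{M/B})\rightarrow\fg^{*}\otimes H^{*}\rightarrow A\rightarrow0 .
\end{equation}
The $R$-module $A$ is torsion and has projective dimension at most one. So the left term is locally free of rank $2g^{2}$.

The sheaf $\Omega_{M/B}$ is flat over $B$, by the exactness of \eqref{conormal} on every fiber. Its equivariant cohomology in degrees above $2g-1$ is free, so the cohomology in degree $2g-1$ commutes with base change. By Lemma~\ref{duality} we get $\dim T^{1}(X,v)=2g^{2}$. Moreover, \eqref{presentation} shows that $H^{2g-1}_{\fg}(\iota)$ is a map between spaces of equal dimension with cokernel $A_{b}$. Hence the image of $j$ has codimension $\tau$.

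Suppose that the Kodaira--Spencer class of $\xi\in T_{B,b}$ lies in the image of $j$. Then $\xi$ induces a locally trivial deformation of $X$. So $\xi$ maps to zero in $\mathcal{E}xt^{1}(\Omega_{X},O_{X})$, which is $(q_{*}\rho^{*}\cN)|_{X}$ by \eqref{tangent seq}. Pulling back along $\sigma$, we see that $\xi$ maps to zero in $\cN_{b}$. But $T_{B,b}\rightarrow\cN_{b}$ is a surjection onto a space of dimension $\tau$. Therefore $T_{B,b}\rightarrow\operatorname{coker}j$ has rank at least $\tau$, and it is surjective.
\end{proof}

\section{The moduli stack near the Torelli locus}
We now prove Theorems~\ref{main smooth}, \ref{main boundary} and \ref{main torelli}, one in each subsection.

\subsection{Smoothness}
Let $\ob:T^{1}(X,v)\rightarrow H^{2}(O_{X})$ be the obstruction to extending $L$. It is the product with $c_{1}(L)$.

\begin{proof}[Proof of Theorem~\ref{main smooth}]
By Lemma~\ref{frames}, the infinitesimal automorphisms of $(X,v)$ form the space $\fg_{b}$. Given a first order deformation of $(X,v)$ to which $L$ extends, the extensions form a torsor under $H^{1}(O_{X})$. The automorphisms act on this torsor through the isomorphism $\theta$. Hence $(X,v,L)$ has no infinitesimal automorphisms, and its tangent space in $\fA_{g}^{\fr}$ is $\ker(\ob)$. In particular $\fA_{g}^{\fr}$ is a Deligne--Mumford stack near this point. Choose an \'etale chart $U\rightarrow\fA_{g}^{\fr}$ and a point $o\in U$ over $(X,v,L)$.

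By Lemma~\ref{duality},
\begin{equation}\label{ob}
\ob(j(h\otimes w))=\pm\,\bar{h}\cup\theta(w).
\end{equation}
So $\ob$ is surjective onto $H^{2}(O_{X})=\bigwedge^{2}H^{1}(O_{X})$. Theorem~\ref{tangent} gives
$$\dim T_{U,o}=2g^{2}-\frac{g(g-1)}{2}=g^{2}+\frac{g(g+1)}{2}.$$
This is the dimension of the open substack of $\fA_{g}^{\fr}$ that lies over $\Ag$. The family $M\rightarrow B$ shows that our point is in the closure of that substack. Hence $\dim_{o}U\geq\dim T_{U,o}$, and $U$ is smooth at $o$. The theorem follows because $\fA_{g}^{\fr}\rightarrow\fA_{g}$ is a $\mathrm{GL}_{g}$-torsor.
\end{proof}

\subsection{The boundary}
We take $U$ to be smooth, affine and connected, and we shrink it around $o$ when needed. Let $\cX\rightarrow U$ be the universal family, and write $D\subset U$ for the complement of the dense open set lying over $\Ag$. After shrinking $B$, there is a morphism $\phi:B\rightarrow U$ with $\phi(b)=o$ that induces $(M,v,L)$.

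\begin{lemma}\label{universal}
After shrinking $U$ the following hold.
\begin{enumerate}
\item $\cX$ is smooth, its sheaf of vertical vector fields is freely generated by the frame, and $D$ is the set of critical values of $\cX\rightarrow U$.
\item Proposition~\ref{jacobian}(3) and Lemma~\ref{H} hold for $\cX\rightarrow U$.
\end{enumerate}
\end{lemma}
\begin{proof}
The smooth scheme $M$ is the preimage of the graph of $\phi$ under the flat morphism $\cX\times B\rightarrow U\times B$. It is therefore cut out by a regular sequence, and $\cX\times B$ is smooth along it. So $\cX$ is smooth near $X$, and by properness we may assume that it is smooth.

Let $\cX^{\circ}$ be the open set from the proof of Lemma~\ref{frames}. It is dense in every fiber and contains the fibers over $U\setminus D$, so its complement has codimension at least two. By reflexivity, the frame is a basis of the vertical vector fields and $v_{1}\wedge\dots\wedge v_{g}$ trivializes $\omega_{\cX/U}^{-1}$. Hence $\cX^{\circ}$ is the whole smooth locus of $\cX\rightarrow U$. This proves (1).

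The numbers $h^{i}(O)$ are equal to $\binom{g}{i}$ for $X$ and for the general fiber. By semicontinuity they are constant near $o$. So the modules $H^{i}(O_{\cX})$ are locally free and commute with base change. The map induced by $\theta$ is an isomorphism at $o$, hence near $o$. The proof of Lemma~\ref{H} now applies.
\end{proof}

We keep the notation $\fg$, $H$ for the corresponding bundles on $U$. Let $\fs$ be the kernel of the surjection $H\otimes\fg\rightarrow H^{2}(O_{\cX})$ given by \eqref{ob}. It is a vector bundle, and there is an exact sequence
\begin{equation}\label{s}
0\rightarrow\fg^{*}\otimes\fg\rightarrow\fs\rightarrow\Sym^{2}\fg\rightarrow0 .
\end{equation}
Let $\Lift_{U}\subseteq T_{U}$ be the sheaf of vector fields that lift locally on $\cX$.

\begin{lemma}\label{lift}
There is a canonical isomorphism $\Lift_{U}\simeq\fs$, under which $\fg^{*}\otimes\fg$ consists of the vector fields that change the frame. The images of $\fs_{o}$ and $T_{B,b}$ span $T_{U,o}$.
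\end{lemma}
\begin{proof}
Since $U$ is \'etale over $\fA_{g}^{\fr}$, a vector field on $U$ is the same as a deformation of $(\cX,v,L)$ over $U[\epsilon]$. It lifts locally on $\cX$ exactly when the deformation of $\cX$ is locally trivial. Such a deformation of $(\cX,v)$ is given by a \v{C}ech cocycle of vertical vector fields, together with compatible corrections of the $v_{i}$ on each open set. These data are classified by $H^{1}_{\fg}(\fg\otimes O_{\cX})=H\otimes\fg$. The bundle $L$ extends if and only if the class lies in $\fs$, and the extension is then unique up to isomorphism, as in Subsection 5.1. This proves the first claim.

The resulting map $\fs_{o}\rightarrow T_{U,o}=\ker(\ob)$ is the restriction of $j$. The image of $T_{B,b}$ lies in $\ker(\ob)$, so the second claim follows from Theorem~\ref{tangent}.
\end{proof}

\begin{lemma}\label{flows}
There is a submersion of analytic germs $\Phi:(B\times\CC^{N},(b,0))\rightarrow(U,o)$ such that $\Phi^{*}\cX$ and $M\times\CC^{N}$ are isomorphic over $B\times\CC^{N}$ near each point of $X$. In particular $\Phi^{-1}(D)=\Delta\times\CC^{N}$.
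\end{lemma}
\begin{proof}
Let $\xi_{1},\dots,\xi_{N}$ generate $\Lift_{U}$, and put
$$\Phi(b',t_{1},\dots,t_{N})=\exp(t_{1}\xi_{1})\circ\dots\circ\exp(t_{N}\xi_{N})\,(\phi(b')).$$
This is a submersion by Lemma~\ref{lift}. Near a point of $X$ choose lifts of the $\xi_{i}$. Their flows cover the flows of the $\xi_{i}$ and give the required isomorphism. By properness, finitely many of these neighborhoods cover both families near $(b,0)$. So the two families have the same critical values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main boundary}]
The germ of $B$ is smooth over the base of the versal deformation of the singularities of $C$, and $\Delta$ is the preimage of the discriminant. So Lemma~\ref{flows} proves (3), and it shows that $D$ is a divisor near $o$.

The flow of a liftable vector field preserves the critical values. Hence $\Lift_{U}\subseteq T_{U}(-\log D)$. We claim that equality holds near $o$. Consider a point $\Phi(b',t)$ with $b'\in\Delta\cap B^{\circ}$. By Lemma~\ref{flows} and Proposition~\ref{nodal}(3), near every critical point above it $\cX$ has the form $z_{1}z_{2}=\delta$, where $\delta$ is a reduced equation of $D$. A vector field $\xi$ with $\xi(\delta)=a\delta$ lifts there to $\xi+az_{1}\partial_{z_{1}}$. By Proposition~\ref{versal}(3), the two sheaves thus agree outside codimension two near $o$. Since $\Lift_{U}$ is locally free, they agree near $o$.

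After shrinking $U$ we obtain $T_{U}(-\log D)\simeq\fs$. So $D$ is free. The logarithmic tangent sheaf of $\fA_{g}$ is by definition the quotient of $T_{U}(-\log D)$ by the vector fields of the $\mathrm{GL}_{g}$-action. By \eqref{s} this quotient is $\Sym^{2}\fg$, and over $\Ag$ the identification is the Kodaira--Spencer map. These identifications are canonical, so they glue.

Let $\fU$ be the union of $\Ag$ and the images of all the charts $U$, as $C$ varies. It is smooth, and it is irreducible because $\Ag$ is dense in it. Parts (2) and (3) have been proved, and (1) is Lemma~\ref{universal}.
\end{proof}

\subsection{The local Torelli theorem}
Let $\fM_{g}^{\fr}$ be the stack of curves with a basis of $H^{1}(O)$. A vector field on $C$ that acts trivially on $H^{0}(\omega_{C})$ kills a nonconstant rational function, so it is zero. Hence $\fM_{g}^{\fr}$ is a Deligne--Mumford stack, and we may take $B$ to be \'etale over it. The morphism $\fM_{g}^{\fr}\rightarrow\fA_{g}^{\fr}$ is a base change of $\mathfrak{t}$, so it suffices to study $d\phi$.

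\begin{proof}[Proof of Theorem~\ref{main torelli}]
Let $\Lift_{B}$ be the kernel of $T_{B}\rightarrow\cN$. It consists of the vector fields that lift locally on $\cC$. The vertical vector fields on $\cC$ form the sheaf $\omega^{-1}$, by reflexivity, and $p_{*}\omega^{-1}=0$. As in Lemma~\ref{lift}, we get an exact sequence of vector bundles
\begin{equation}\label{liftB}
0\rightarrow\fg^{*}\otimes\fg\rightarrow\Lift_{B}\rightarrow R^{1}p_{*}\omega^{-1}\rightarrow0 .
\end{equation}

Sections of $\phi^{*}T_{U}$ are deformations of $(M,v,L)$ over $B[\epsilon]$. By the proof of Lemma~\ref{lift}, the locally trivial ones form the subsheaf $\phi^{*}\fs$. By \eqref{tangent seq} and the existence of the section $\sigma$, a vector field on $B$ lifts locally on $M$ if and only if it lies in $\Lift_{B}$. So $d\phi$ induces an injection
$$T_{B}/\Lift_{B}\rightarrow\phi^{*}T_{U}/\phi^{*}\fs .$$
It is surjective near $b$ by Lemma~\ref{lift} and Nakayama's lemma. Comparing \eqref{s} with \eqref{liftB}, we obtain quasi-isomorphisms of complexes of vector bundles
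$$[T_{B}\rightarrow\phi^{*}T_{U}]\ \simeq\ [\Lift_{B}\rightarrow\phi^{*}\fs]\ \simeq\ [R^{1}p_{*}\omega^{-1}\rightarrow\Sym^{2}\fg].$$
Over the locus of smooth curves the last map is the differential of the period map. Up to a nonzero constant, it is dual to the multiplication map $\Sym^{2}p_{*}\omega\rightarrow p_{*}\omega^{2}$. By density this holds on all of $B$.

Thus the kernel and the cokernel of $d\phi$ at $b$ are dual to the cokernel and the kernel of
$$\Sym^{2}H^{0}(\omega_{C})\rightarrow H^{0}(\omega_{C}^{2}).$$
This map is surjective if $C$ is not hyperelliptic. If $C$ is hyperelliptic, its image has dimension $2g-1$, which equals $3g-3$ only for $g=2$.
\end{proof}

\appendix

\section{A calculation for a curve with one node}
Here we identify the element $e$ of Corollary~\ref{e} at a point of $\Sigma^{\circ}$. We use the notation of Proposition~\ref{nodal} and of the proof of Lemma~\ref{surjective}.

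\begin{applemma}\label{nodal kernel}
Suppose that the only singularity of $C$ is one node. Then the kernel of $\res:H_{b}\rightarrow\CC$ is the orthogonal complement of $e$.
\end{applemma}
\begin{proof}
We work in the analytic topology. By Corollary~\ref{e} and base change, $e$ spans the kernel of $H^{1}_{\fg}(O_{X})\rightarrow H^{1}_{\fg}(O_{Y})$. Let $n:\widetilde{X}\rightarrow X$ be the normalization. Taking the difference along the two sections gives exact sequences
$$0\rightarrow\CC_{X}\rightarrow n_{*}\CC_{\widetilde{X}}\rightarrow\CC_{Y}\rightarrow0,\qquad0\rightarrow O_{X}\rightarrow n_{*}O_{\widetilde{X}}\rightarrow O_{Y}\rightarrow0 .$$
Let $\gamma\in H^{1}(X,\CC)$ be the coboundary of $1$. Its image in $H^{1}(O_{X})$ is nonzero, because $\widetilde{X}$ is connected. It vanishes on $\widetilde{X}$, and hence on $Y$, which lifts to $\widetilde{X}$. So its image under $H^{1}(X,\CC)\rightarrow H^{1}_{\fg}(O_{X})$ is a nonzero multiple of $e$. The Abel map lifts to a map $\widetilde{C}\rightarrow\widetilde{X}$, so $\alpha^{*}\gamma\in H^{1}(C,\CC)$ vanishes on $\widetilde{C}$.

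Let $I$ be the ideal of the node. Then $I\omega_{C}=\nu_{*}\Omega_{\widetilde{C}}$, and the complex $O_{C}\rightarrow I\omega_{C}$ is a resolution of the constant sheaf. Hence $\ker(\res)$ is the image of $H^{1}(C,\CC)$. Since $H^{2}(C,\CC)=H^{2}(\widetilde{C},\CC)$, the cup product of $\alpha^{*}\gamma$ with any class in $H^{1}(C,\CC)$ is zero. So $\ker(\res)\subseteq e^{\perp}$, and both are hyperplanes.
\end{proof}

\section{A lemma on finite algebras}
The following lemma is used in the proof of Theorem~\ref{tangent}.

\begin{applemma}\label{koszul}
Let $A$ be a finite dimensional commutative $\CC$-algebra, and let $\varepsilon:N\rightarrow A$ be a surjective linear map. Let $V\subseteq A$ be a subspace that contains $1$ and generates $A$ as an algebra. Then the kernel of the map $N\otimes A\rightarrow A$, $u\otimes a\mapsto\varepsilon(u)a$, is spanned by the elements
$$u'\otimes v\,\varepsilon(u)-u\otimes v\,\varepsilon(u'),\qquad u,u'\in N,\ v\in V.$$
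\end{applemma}
\begin{proof}
Let $P$ be the span of these elements. Taking $v=1$ and $u'\in\ker\varepsilon$, we see that $P$ contains $\ker(\varepsilon)\otimes A$. So we may assume that $N=A$ and $\varepsilon=\mathrm{id}$.

Let $I$ be the kernel of the multiplication $A\otimes A\rightarrow A$. Write $I=I^{+}\oplus I^{-}$, where $I^{+}$ consists of the symmetric tensors in $I$ and $I^{-}$ of all antisymmetric tensors. In the ring $A\otimes A$ we have $P=I^{-}\cdot(1\otimes V)$, and in particular $I^{-}\subseteq P$. For $a\in A$ put
$$s(a)=\tfrac12(1\otimes a+a\otimes1),\qquad d(a)=\tfrac12(1\otimes a-a\otimes1).$$
Then $1\otimes a=s(a)+d(a)$ and $I^{-}s(a)\subseteq I^{-}$. Hence $I^{-}d(v)\subseteq P$ for $v\in V$. The identity
$$d(aa')=s(a)d(a')+s(a')d(a)$$
shows that the elements $a$ with $I^{-}d(a)\subseteq P$ form a subalgebra. It contains $V$, so it is all of $A$. Therefore $P$ contains all the products $d(a)d(a')$.

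An element of $I^{+}$ has the form $\sum(a_{i}\otimes a_{i}'+a_{i}'\otimes a_{i})$ with $\sum a_{i}a_{i}'=0$, and it equals $-4\sum d(a_{i})d(a_{i}')$. So $I^{+}\subseteq P$, and $P=I$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al1} V. Alexeev, \emph{Complete moduli in the presence of semiabelian group action}, Ann. of Math. 155 (2002).
\bibitem{Al2} V. Alexeev, \emph{Compactified Jacobians and Torelli map}, Publ. Res. Inst. Math. Sci. 40 (2004).
\bibitem{Al3} V. Alexeev, \emph{On extra components in the functorial compactification of $A_g$}, in: Moduli of abelian varieties, Progr. Math. 195, 2001.
\bibitem{AIK} A. Altman, A. Iarrobino, S. Kleiman, \emph{Irreducibility of the compactified Jacobian}, in: Real and complex singularities (Oslo 1976), 1977.
\bibitem{Ar} D. Arinkin, \emph{Cohomology of line bundles on compactified Jacobians}, Math. Res. Lett. 18 (2011).
\bibitem{AF} D. Arinkin, R. Fedorov, \emph{Partial Fourier--Mukai transform for integrable systems with applications to Hitchin fibration}, Duke Math. J. 165 (2016).
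\bibitem{CMKV} S. Casalaina-Martin, J. L. Kass, F. Viviani, \emph{The local structure of compactified Jacobians}, Proc. London Math. Soc. 110 (2015).
\bibitem{SGA3} M. Demazure, A. Grothendieck, \emph{Sch\'emas en groupes} (SGA 3), Lecture Notes in Math. 151, 1970.
\bibitem{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem{FGS} B. Fantechi, L. G\"ottsche, D. van Straten, \emph{Euler number of the compactified Jacobian and multiplicity of rational curves}, J. Algebraic Geom. 8 (1999).
\bibitem{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, seconde partie}, Publ. Math. IH\'ES 17 (1963).
\bibitem{KM} S. Kleiman, R. V. Martins, \emph{The canonical model of a singular curve}, Geom. Dedicata 139 (2009).
\bibitem{Ko} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. 123 (1986).
\bibitem{Li} M. Li, \emph{The Poincar\'e line bundle and autoduality of Hitchin fibers}, arXiv preprint, 2020.
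\bibitem{Ma} D. Matsushita, \emph{Higher direct images of dualizing sheaves of Lagrangian fibrations}, Amer. J. Math. 127 (2005).
\bibitem{MRV} M. Melo, A. Rapagnetta, F. Viviani, \emph{Fine compactified Jacobians of reduced curves}, Trans. Amer. Math. Soc. 369 (2017).
\bibitem{OS} T. Oda, C. S. Seshadri, \emph{Compactifications of the generalized Jacobian variety}, Trans. Amer. Math. Soc. 253 (1979).
\bibitem{Ol} M. Olsson, \emph{Compactifying moduli spaces for abelian varieties}, Lecture Notes in Math. 1958, 2008.
\bibitem{Sa} K. Saito, \emph{Theory of logarithmic differential forms and logarithmic vector fields}, J. Fac. Sci. Univ. Tokyo 27 (1980).
\bibitem{So} A. Soucaris, \emph{The ampleness of the theta divisor on the compactified Jacobian of a proper and integral curve}, Compositio Math. 93 (1994).
\bibitem{We} J. Weyman, \emph{Cohomology of vector bundles and syzygies}, Cambridge University Press, 2003.
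\end{thebibliography}

\end{document}
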